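# Geometric formality is flexible in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed oriented manifold of dimension $2p$ with $p\ge 20(b_p(M)+3)^2$. We prove that $M$ carries a smooth Riemannian metric for which every harmonic $p$-form has constant length. Hence all highly connected manifolds in this range are geometrically formal. In particular, there are simply connected geometrically formal manifolds that are rationally hyperbolic.

## 1. Introduction

A Riemannian metric is *formal* if wedge products of harmonic forms are harmonic. A closed manifold is *geometrically formal* if it admits such a metric. Kotschick [K1] observed that harmonic forms then have constant length, and treated formality as a weak reduction of holonomy. He proved that a closed oriented geometrically formal manifold of dimension at most four has the real cohomology of a compact symmetric space. In particular, $\#_g(S^p\times S^p)$ is not geometrically formal for $g\ge2$ and $p=1,2$.

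Later work has mostly given further obstructions and classifications [Bä, GN, K2, KT, T]. Amann and Ziller [AZ] list the known examples:

- metrics all of whose harmonic forms are parallel;
- certain homogeneous spaces with the real cohomology of a product of two spheres, following Kotschick and Terzić [KT];
- products and finite quotients of these.

To my knowledge, no simply connected rationally hyperbolic example was known. Berdnikov and Manin [BM] proved that $\#_g(S^p\times S^p)$ is *scalable* when $2g\le\binom{2p}{p}$. This weaker property asks for a multiplicative choice of representatives that need be neither smooth nor harmonic.

We show that the low-dimensional rigidity disappears in a stable range.

**Theorem A.** *Let $M$ be a closed connected oriented manifold of dimension $n=2p$, let $b=b_p(M)$, and assume $p\ge20(b+3)^2$. Then $M$ has a smooth metric for which every harmonic $p$-form has constant length.*

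*More precisely, let $B$ be the intersection form on $H=H^p(M;\mathbb R)$. Let $S$ be any endomorphism of $H$ such that $S^2=(-1)^p$ and $\langle u,v\rangle=B(u,Sv)$ is an inner product. There is a metric of volume one whose Hodge star induces $S$, and for which the harmonic representatives of $u,v$ have inner product $\langle u,v\rangle$ at every point.*

Such an $S$ always exists: take the Hodge star of any metric.

**Corollary B.** *If in addition $b_k(M)=0$ for $0<k<p$, then $M$ is geometrically formal.*

Indeed, the only products to check are those of two harmonic $p$-forms, and these are constant multiples of the volume form. There is no condition on the smooth structure or the characteristic classes.

**Corollary C.** *The manifold $\#_g(S^p\times S^p)$ is geometrically formal for $p\ge20(2g+3)^2$. There are simply connected, rationally hyperbolic, geometrically formal manifolds in every dimension at least $1962$.*

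For $g\ge2$ the rank of $\pi_p$ is too large for rational ellipticity [FHT, §32]. Products with spheres supply the other dimensions. For $p$ odd and $g\ge 2$ the Euler characteristic is negative, so the real cohomology is not that of any compact symmetric space.

Some restriction on $b$ is necessary, since constant length forces $b\le\binom np$. I do not claim that our range is optimal.

**Method.** We write the problem as a pointwise condition $K$ on closed forms. Besides a self-duality equation, $K$ contains the equation $Q$ that prescribes the wedge products. Products of closed forms are weakly continuous, so oscillations cannot repair $Q$, and we must work inside it.

Section 4 shows that, by degenerating the metric, $K$ becomes ample inside $Q$ in most directions. Section 5 constructs an open subset $R\subset Q$ whose closed sections can be corrected to exact smooth solutions. Section 6 constructs a closed section of $R$.

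The oscillations are those of Nash and Gromov [G]. Convex integration within a weakly continuous constraint was developed, for Lipschitz maps, by Müller and Šverák [MŠ].

## 2. Linear algebra

Assume $b\ge1$, so that $p\ge320$ and $b^2\le p/20$. Fix a background metric of volume one, to be specified in §6, with volume form $\mu$. Let $e_i$ be an orthonormal basis of $H$. Note that $S$ is orthogonal.

Split the bilinear forms on $H$ as $\mathfrak q\oplus\mathfrak k$, where $\mathfrak q$ consists of the $(-1)^p$-symmetric forms and $\mathfrak k$ of those of the opposite symmetry. Put
$$V=\operatorname{Hom}(H,\Lambda^pT^*M),\qquad q(z)(u,v)=\frac{z(u)\wedge z(v)}{\mu},\qquad Q=\{q=B\}.$$
A smooth section $z$ of $V$ is *admissible* if each $z(u)$ is a closed form representing $u$. In that case $\int(q(z)-B)\mu=0$.

Let $\widetilde K$ be the bundle of pairs $(g,z)$, where $g$ is an inner product with volume form $\mu$ and
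$$*_gz=zS,\qquad z:H\to(\Lambda^p,g)\ \text{ is isometric}.$$
Given the first condition, the second is equivalent to $z\in Q$. **Theorem A follows once we find a smooth section $(g,z)$ of $\widetilde K$ with $z$ admissible.**

Until §5 we work at one point of $M$. Fix a covector $\xi\ne0$, and put
$$T=\ker\xi,\qquad \mathsf A=\operatorname{Hom}(H,\Lambda^pT^*).$$
Let $W_\xi$ be the kernel of the restriction $V\to\mathsf A$. For $a\in\mathsf A$, write $a_i=a(e_i)$, and let $V_a$ be the affine space of extensions of $a$. For $z\in V_a$ and $w\in W_\xi$ we have
$$q(z+w)=q(z)+2m_a(w)_{\mathfrak q},\qquad m_a(w)(u,v):=\frac{z(u)\wedge w(v)}\mu .\tag{1}$$
The map $m_a$ depends only on $a$. Thus $Q\cap V_a$ is affine. Put $D_a=\ker m_a\subset W_\xi$, also written $D_\xi(z)$.

A metric $g$ with volume form $\mu$ is the same as a pair $(G,\nu)$. Here $G\in\operatorname{Sym}^2T$ is the induced inner product on $T^*$, and $\nu$ is the normal vector with $\xi(\nu)=1$. Extend $a$ by $\iota_\nu a=0$. The unique solution of $*_gz=zS$ in $V_a$ is then
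$$z(G,\nu)=a+*_gaS^{-1}.$$
It is isometric exactly when $\Phi_a(G)=I$, where
$$\Gamma_a(G)=\big(\langle a_i,a_j\rangle_G\big),\qquad \Phi_a=\Gamma_a+S\Gamma_aS^{-1}.$$
The map $\Phi_a$ takes values in the symmetric matrices commuting with $S$. Let $Y_a$ be the set of positive definite solutions of $\Phi_a(G)=I$ at which $\Phi_a$ is a submersion.

We shall use two formulas. First, the wedge product identifies $W_\xi^*$ with $\mathsf A$. For fixed $\nu$, an affine function on $V_a$ evaluated at $z(G,\nu)$ therefore has the form
$$\text{const}+E_\varphi(G),\qquad E_\varphi(G)=\sum_i\langle\varphi_i,a_i\rangle_G,\tag{2}$$
where $\varphi\in\mathsf A$ represents its linear part. The function is constant along $D_a$ exactly when all $\varphi_i$ lie in $a(H)$.

Second, for $X\in T$,
$$z(G,\nu+X)=z(G,\nu)-\xi\wedge\iota_Xa.\tag{3}$$
We call these translations *shifts*. Their images under $m_a$ lie in $\mathfrak k$. Call $a$ *twisting* if these images fill $\mathfrak k$.

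## 3. Generic forms

Let $\rho(h)$ denote the derivation of the exterior algebra induced by an endomorphism $h$.

**Lemma 1.**

1. *If $0\ne h\in\operatorname{End}\mathbb C^r$ and $r>p$, then $\rho(h)$ has rank at least $\binom{r-2}{p-1}$ on $\Lambda^p\mathbb C^r$.*
2. *If every nonzero member of an $m$-dimensional space of complex quadratic forms has rank at least $2m$, then their common zero set has codimension $m$.*
3. *Take $m$ homogeneous polynomials of positive degree on a complex vector space, or on the cone over a Grassmannian. If their critical locus, together with the origin, has codimension at least $m+2$, then they form a regular sequence generating a prime ideal.*

*Proof.* (1) Scalars have full rank. Any other $h$ degenerates, by conjugation and scaling, to the elementary matrix $E_{12}$, for which equality holds.

(2) The differentials are dependent only on the union of the kernels of the nonzero quadratic forms. This union has codimension at least $2m-(m-1)$.

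(3) The zero set has codimension $m$ and is nonsingular in codimension one. The ambient ring is Cohen–Macaulay [H]. So the sequence is regular, and the quotient is normal by Serre's criterion. A connected graded normal ring is a domain. ∎

Consider the following conditions on $a\in\mathsf A$.

- **(G1)** The map $T^*\otimes H\to\Lambda^{p+1}T^*$, $\zeta\otimes u\mapsto\zeta\wedge a(u)$, is injective.
- **(G2)** The $a_i$ form a regular sequence generating a prime ideal on the cone over $\mathrm{Gr}_p(T_{\mathbb C})$.
- **(G3)** The components of the traceless part of $\Phi_a$ generate a prime ideal on $\operatorname{Sym}^2T_{\mathbb C}$.

**Lemma 2.** *These conditions fail only in codimension at least $p^2/4$. For fixed $G>0$, so does the condition that $\Gamma_a$ be a submersion at $G$. The non-twisting $a$ have codimension at least two.*

*Proof.* It suffices to bound complex codimensions. A given nonzero tensor in the kernel in (G1) imposes at least $\binom{n-2}p$ linear conditions on $a$. Such tensors depend on fewer than $bn$ parameters. This handles (G1).

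The cone in (G2) has dimension $e=p(p-1)+1$. A given nonzero point is critical for a set of $a$ of codimension $e-b+1$. Hence the $a$ whose critical locus has codimension at most $b+1$ have codimension at least $e-2b$. Lemma 1(3) applies to all other $a$.

For (G3), fix a complex $G$ of rank $r\ge p+5$. If $G$ is critical for $\Gamma_a$, then some nonzero symmetric matrix $(u_{ij})$ satisfies
$$\sum u_{ij}\langle\rho(h)a_i,a_j\rangle_G=0$$
for all $G$-symmetric endomorphisms $h$ of $T^*_{\mathbb C}/\ker G$. For fixed $(u_{ij})$ this is a system of $r(r+1)/2$ quadrics in $a$. Each nonzero member has rank at least
$$\tbinom{r-2}{p-1}\ge\tbinom{r-2}4\ge r(r+1).$$
By Lemma 1(2), $G$ is critical only for a set of $a$ of codimension at least $r(r+1)/2-b^2$. Taking $r=n-1$ proves the assertion about fixed $G$.

The tensors $G$ of rank at most $p+4$ have codimension $(p-5)(p-4)/2\ge p^2/3$. So the critical pairs $(a,G)$ have codimension at least $p^2/3$. Counting fibre dimensions as before, (G3) holds outside codimension $p^2/3-b^2-1$.

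Finally, fix $0\ne\kappa\in\mathfrak k$. The quadrics $\sum\kappa_{ij}a_i\wedge\iota_Xa_j$ have rank at least $\binom{n-2}{p-1}$ for $X\neq0$. So the non-twisting $a$ have codimension at least $n-1-b^2$. ∎

Let $\mathcal B_0\subset\mathsf A$ be the closure of the set where (G1)–(G3) do not all hold. Define an open subset $K\subset\widetilde K$ by two requirements:

- $\rho(h)z\ne0$ for every nonzero traceless $g$-symmetric $h$;
- for every $\xi\neq0$, the restriction $a$ lies outside $\mathcal B_0$, and $\Gamma_a$ is a submersion at $G$.

**Lemma 3.**

1. *The set $\widetilde K\setminus K$ has codimension at least $p^2/5$. The projection $(g,z)\mapsto z$ embeds $K$ in $Q$. As a submanifold of $V$, $K$ is transverse to every $W_\xi$.*
2. *There is an integer $r_0$ such that, for all $\sigma\in K$ and $\xi\ne0$, an affine function whose $r_0$-jet along $K\cap(\sigma+W_\xi)$ vanishes at $\sigma$ is constant along $D_\xi(\sigma)$.*
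3. *If nonzero covectors $\xi_k$ span the cotangent space, then $T_\sigma Q=T_\sigma K+\sum_kD_{\xi_k}(\sigma)$.*

*Proof.* (1) For fixed $g$ and $\xi$, restriction identifies $V^+=\{*_gz=zS\}$ with $\mathsf A$. In the estimate of Lemma 2, letting $\xi$ vary costs at most $n$ dimensions. Imposing that $z$ be isometric costs at most $b^2$.

For traceless symmetric $h\neq0$, the symmetric operator $\rho(h)$ anticommutes with $*$. Its rank on $V^+$ is therefore at least $\frac12\binom{n-2}{p-1}$, while $h$ has fewer than $n^2$ parameters. This gives the codimension bound.

Anticommutation also shows that $g$ is a critical point of the geodesically convex function $g'\mapsto|z|_{g'}^2$ on metrics with volume form $\mu$. Its Hessian is a positive multiple of $|\rho(h)z|^2$. On $K$, therefore, $g$ is the unique minimum and depends smoothly on $z$. Transversality says that $K\to\mathsf A$ is a submersion, and this follows from the submersivity of $\Phi_a$.

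(2) The functions (2) have degree at most $p$ in $G$, and $Y_a$ is cut out by at most $b^2$ equations of degree $p$. By Bézout's theorem, vanishing of the jet of order $r_0=p^{b^2+1}$ forces $E_\varphi$ to equal a constant $c$ on a neighbourhood of $G$ in $Y_a$.

The homogeneous polynomial $E_\varphi-(c/b)\operatorname{tr}\Phi_a$ then vanishes on an open set of regular real points of the variety in (G3). It is therefore a linear combination of the generators. So, after changing the $\varphi_i$ by elements of $a(H)$, we have $E_\varphi\equiv0$.

Evaluating at tensors $G$ of rank $p$ gives $\sum\varphi_ia_i=0$ on the Grassmannian. Since the $a_i$ form a regular sequence, $\varphi_i\in a(H)$.

(3) Suppose $\zeta\in V$ annihilates every $D_{\xi_k}(\sigma)$ under the wedge pairing. Then $\zeta=\sigma A_k$ on $\ker\xi_k$ for some $A_k\in\operatorname{End}H$. By (G1), $\sigma$ stays injective on restriction to subspaces of codimension two. Hence the $A_k$ agree, and $\zeta=\sigma A$. As $\sigma(H)$ is $*$-invariant, this shows
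$$\textstyle\sum_k D_{\xi_k}(\sigma)=\{w:\sigma^*w=0\},$$
where $\sigma^*$ is the $g$-adjoint.

Now $w\in T_\sigma Q$ exactly when $A=\sigma^*w$ preserves $B$ infinitesimally. This means that the skew part of $A$ commutes with $S$ and the symmetric part anticommutes with $S$. The first kind is realised by $\sigma A\in T_\sigma K$. The second is realised by varying $G$ in $Y_a$, since then $S^{-1}AS=\dot\Gamma_a$ and $\Gamma_a$ is a submersion. ∎

Enlarge $\mathcal B_0$ by adding those $a$ over which the fibre of $\widetilde K\setminus K$ has dimension at least $\dim\widetilde K-\dim\mathsf A-n$. Call the closure $\mathcal B$. It is semialgebraic and $GL(T)$-invariant, and
$$\operatorname{codim}\mathcal B\ge p^2/5-n>n+b^2.$$
For $a\notin\mathcal B$, the pairs $(G,\nu)$ with $G\in Y_a$ that do not belong to $K$ have codimension greater than $n$.

## 4. Ample pairs

Let $\mathcal Y=\{(a,G):G\in Y_a\}$. Its projection to $\mathsf A$ is a submersion. When $\Phi_a(G)$ is a positive multiple of $I$, we tacitly rescale to make it $I$.

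Call $(a,G)\in\mathcal Y$ *wide* if the variety $\{P\in\mathrm{Gr}_p(T):a|_P=0\}$ has a nonempty open set $Z$ of points at which its $b$ equations are transverse, with the following property:

> If $E_\varphi$ is bounded above on the component of $G$ in $Y_a$, then every $\varphi_i$ vanishes on $Z$.

When (G2) holds, the conclusion implies $\varphi_i\in a(H)$. Wideness also implies that $a$ is injective.

Let $\mathcal A$ be the interior of the set of wide pairs. It is $GL(T)$-invariant. It is a union of components of the fibres $Y_a$, because a path in one fibre of a submersion persists in nearby fibres. Thus, **to prove $(a,G)\in\mathcal A$, it suffices to find a path in $Y_a$ starting at $G$ along which the pair converges, modulo $GL(T)$, to an element of $\mathcal A$.**

Call $a$ *simple* if there are a linear map $X:H\to T$ and a $(p-1)$-form $\gamma\ne0$ with
$$\iota_{X(u)}a(v)=\langle u,v\rangle\gamma,\qquad \iota_{X(u)}\gamma=0 .$$

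**Lemma 4.** *If $a$ is simple and $\Phi_a(G)$ is scalar, then $(a,G)\in\mathcal A$.*

*Proof.* First take $a^\infty_i=y^i\wedge x^1\wedge\dots\wedge x^{p-1}$, where $x^0,\dots,x^{p-1},y^1,\dots,y^b$ are orthonormal covectors for $G_0$. Let $P_0$ be the plane dual to $x^0,\dots,x^{p-1}$, and put $\omega=x^0\wedge\dots\wedge x^{p-1}$. The map
$$G\longmapsto\big(\Phi_a(G),\ (\langle\omega,a_i\rangle_G)_i\big)$$
is a submersion at $G_0$ for $a=a^\infty$: vary $G(y^i,y^j)$ and $G(x^0,y^i)$.

Hence $(a^\infty,G_0)$ has a bounded neighbourhood $\mathcal N$ in $\mathcal Y$ that is a product over a ball in $\mathsf A$, with connected fibres. On each fibre, $(\langle\omega,a_i\rangle_G)_i$ takes every value in a fixed ball about zero.

Let $(a,G)$ be close to $(a^\infty,G_0)$. The equations $a|_P=0$ are transverse near $P_0$ and have solutions there. Take any such solution close to $P_0$. After a small rotation we may assume it is $P_0$.

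Decompose forms by their degree $k$ in $P_0^\perp$, so that $a^{(0)}=0$. For $0<s\le1$, an element of $GL(T)$ sends $a$ and $\varphi$ to
$$a^s=\sum_{k\ge1}s^{k-1}a^{(k)},\qquad \varphi_i^s=s^{-1}\varphi_i(P_0)\,\omega+O(1).$$
The form $a^s$ is at least as close to $a^\infty$ as $a$ is. Transporting back the fibres of $\mathcal N$ over the $a^s$ gives a connected subset of $Y_a$ containing $G$. On it, $E_\varphi$ takes the values
$$s^{-1}\sum_i\varphi_i(P_0)\langle\omega,a_i^s\rangle_{G'}+O(1),\qquad (a^s,G')\in\mathcal N.$$
These are unbounded above unless all $\varphi_i(P_0)$ vanish. So $(a^\infty,G_0)\in\mathcal A$.

Now let $a$ be simple. Double contractions of $a$ with vectors in $X(H)$ vanish, so
$$\Gamma_a\Big(G+\sum h_{ij}X(e_i)\otimes X(e_j)\Big)=\Gamma_a(G)+|\gamma|_G^2\,h .$$
Thus $\Phi_a$ is a submersion everywhere, and it stays scalar along $h=sI$, $s\ge0$.

Split $T^*=y(H)\oplus\operatorname{Ann}X(H)$ orthogonally for $G$, with $y$ dual to $X$. As $s\to\infty$, the pair converges modulo $GL(T)$ to $(y\wedge\gamma,\ I\oplus G')$. For this limiting form, $\Phi$ is scalar for every choice of $G'$. Choose a nonzero monomial of $\gamma$ in an orthonormal basis, and shrink the other basis covectors of $\operatorname{Ann}X(H)$. The pair then converges modulo $GL(T)$ to $(a^\infty,G_0)$. ∎

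We next construct a point of $\widetilde K$ all of whose restrictions lie in $\mathcal A$. Put
$$k=4b+9,\qquad L=(H\oplus\mathbb Rw\oplus\mathbb Rw')\otimes\mathbb R^k,\qquad \omega(u)=\sum_c(u\otimes\epsilon_c)\wedge(w\otimes\epsilon_c).$$
Here $w,w'$ are orthonormal, and $\epsilon_c$ is any orthonormal basis of $\mathbb R^k$. A *block* is a subspace $J=(H\oplus\mathbb Rw\oplus\mathbb Rw')\otimes\epsilon$ with $|\epsilon|=1$. Since $k>4(b+2)$, any four vectors are orthogonal to some block. Also $\dim L\le4(b+3)^2\le p/5$.

Choose $\ell\in\{2\dim L,\,2\dim L+1\}$ with $p-\ell$ even. Split the Euclidean space of covectors orthogonally as
$$\mathbb R^n=U_1\oplus U_2\oplus U_0,\qquad \dim U_1=\dim U_2=\ell.$$
Take orthogonal copies $L_1,L_3\subset U_1$ and $L_2\subset U_2$ of $L$, with corresponding forms $\omega_1,\omega_3,\omega_2$.

Let $\eta\in\Lambda^{p-\ell-2}U_0$ be a power of the standard symplectic form, normalised to length one. By unitary invariance, $|\iota_\xi\eta|^2=\vartheta|\xi|^2$ for $\xi\in U_0$, where
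$$\vartheta=\frac{p-\ell-2}{2p-2\ell}<\frac12.$$
Choose a unit $\eta'\in\Lambda^{p-2}U_0$ and $\varepsilon>0$ with $\vartheta+\varepsilon^2\le\frac12$. Set
$$\gamma_1=\frac{\mathrm{vol}_{U_2}\wedge\eta+\varepsilon\eta'}{\sqrt{1+\varepsilon^2}},\qquad \gamma_2=\frac{\mathrm{vol}_{U_1}\wedge\eta+\varepsilon\eta'}{\sqrt{1+\varepsilon^2}}.$$
For every unit $\xi\in\mathbb R^n$,
$$|\iota_\xi\gamma_1|^2+|\iota_\xi\gamma_2|^2\le(1+\varepsilon^2)^{-1}<1.\tag{4}$$
Finally put
$$\beta=\omega_1\wedge\gamma_1+\omega_2\wedge\gamma_2,\qquad \sigma_*=(4k)^{-1/2}(\beta+*\beta S^{-1}).$$
The four summands are orthogonal, as their degrees in $U_1,U_2$ show. Hence $\sigma_*$, with the Euclidean metric, belongs to $\widetilde K$.

**Lemma 5.** *Let $\xi,\zeta$ be orthonormal covectors. Let $v=\zeta\wedge v'\in V$, where $v'$ takes values in $\Lambda^{p-1}(L_3\oplus U_0)$. Put $a=(\sigma_*+v)|_T$. If $\Phi_a$ is scalar at the Euclidean metric $G_0$, then $(a,G_0)\in\mathcal A$.*

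*Proof.* By (4), choose $i\in\{1,2\}$ with
$$\kappa':=|\iota_\xi\gamma_i|^2<\kappa:=|\xi\wedge\gamma_i|^2.$$
Choose a block $J\subset L_i$ orthogonal to $\xi$ and $\zeta$. Up to a common factor, $a$ is the sum of the restrictions of three terms:

- the map $u\mapsto(u\otimes\epsilon)\wedge(w\otimes\epsilon)\wedge\gamma_i$;
- its Hodge star composed with $S^{-1}$;
- a remainder whose components have degree $0$ or $b+2$ in $J$.

Give $J$ the metric $h\oplus s\oplus s^{-1}$, where $h$ commutes with $S$ and $\det h=1$. The three terms remain orthogonal, because they have different degrees in $w\otimes\epsilon$ and $w'\otimes\epsilon$. Therefore
$$4k\,\Gamma_a=s\kappa h+s^{-1}\kappa'h^{-1}+\text{const}.$$

For $h=I$ and $s\ge1$, the matrix $\Phi_a$ stays scalar. Its derivative in traceless directions of $h$ is multiplication by a positive multiple of $s\kappa-\kappa'/s>0$. Rescaling $G$ supplies the scalar direction. So the path lies in $Y_a$.

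As $s\to\infty$, it converges modulo $GL(T)$ to the first term. That term is simple, so Lemma 4 applies. ∎

## 5. From an open condition to exact solutions

We now regard $K\subset Q\subset V$ as bundles over $M$. Their tangent spaces are taken fibrewise, and norms refer to the background metric.

**Proposition 6.** *There are an open set $R\subset Q$ and a fibre-preserving map $j:K\to R$ such that, if $R$ has an admissible section, then so does $K$. The map $j$ can be taken arbitrarily close to the inclusion in the strong $C^1$ topology.*

We need two lemmas.

**Lemma 7.** *Let $z$ be closed. Suppose that on an open set $df\ne0$ and $a=z|_{\ker df}$ satisfies (G1). Let $\Theta$ be an $(n-1)$-form with values in $\mathfrak q\oplus\mathfrak k$, compactly supported there, with $df\wedge\Theta=0$. Then there is $\psi=df\wedge\psi'$ with $m_a(d\psi)\mu=d\Theta$. Pointwise, $\psi$ depends linearly on $\Theta$ and smoothly on $a$.*

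*Proof.* By the dual of (G1), we can solve $z(u)\wedge\psi(v)=(-1)^p\Theta(u,v)$ pointwise. Take the solution of least norm and differentiate. ∎

Here $d\psi\in W_{df}$, so (1) applies. Only derivatives along the levels of $f$ occur in $d\psi$.

Fix an embedding $(f_1,\dots,f_N):M\to\mathbb R^N$. A *laminate* at $x\in M$ is a smooth map from the torus $(\mathbb R/2\pi\mathbb Z)^N$ to $V_x$ of the form
$$y(\theta)=\bar y+\sum_k df_k\wedge v_k(\theta_1,\dots,\theta_k),$$
where $v_k$ has mean zero in $\theta_k$. Its *mean* is $\bar y$.

For a smooth family of laminates over $M$, let $\hat v_k$ be the primitive of $v_k$ in $\theta_k$ with mean zero. Then
$$d\sum_k\lambda^{-k}\hat v_k(x,\lambda f_1,\dots,\lambda^kf_k)=y(x,\lambda f_1,\dots,\lambda^Nf_N)-\bar y(x)+O(\lambda^{-1}).\tag{5}$$

Let $\pi$ be the fibrewise nearest-point retraction onto $K$, defined near $K$.

**Lemma 8.** *Let $\varepsilon:K\to(0,\infty)$ be continuous. There are an open set $R\subset Q$, a map $j:K\to R$ arbitrarily close to the inclusion, and a smooth family of laminates $y_z$, $z\in R$, such that*
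$$\bar y_z=z,\qquad y_z(\theta)\in K,\qquad |y_z(\theta)-\pi z|<\varepsilon(\pi z).$$

*Proof.* Choose compact sets $M_k\subset\{df_k\ne0\}$ such that, at each $x$, the $df_k$ with $x\in M_k$ span $T_x^*M$. By Lemma 3(3), there is a continuous $\delta>0$ on $K$ with the following property. If a unit functional on $V_x$ has norm less than $\delta(\sigma)$ on $T_\sigma K$ and on each of these $D_{df_k}(\sigma)$, then it has norm less than $\frac12$ on $T_\sigma Q$.

We construct laminates $y(\sigma,\eta;\theta)$ with values in $K$ and mean $\beta(\sigma,\eta)\in Q$. Here $\eta$ is a finite-dimensional parameter, and $(\sigma,\eta)$ ranges over a neighbourhood of $K\times0$. Start with $y=\sigma$, and introduce $\theta_N,\dots,\theta_1$ in this order.

Throughout, $y(\cdot,0;\theta)$ stays as close to the identity as we wish in the strong $C^\infty$ topology. Introducing $\theta_k$ will achieve:

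> $(P_k)$ Over $M_k$, every unit functional annihilating the image of $d\beta(\sigma,0)$ has norm less than $\delta(\sigma)$ on $D_{df_k}(\sigma)$.

The derivative is taken in both $\sigma$ and $\eta$. This property is stable under strongly $C^1$-small changes of $\beta$.

Suppose $\theta_{k+1},\dots,\theta_N$ have been introduced. For small $\eta$, the immersion $\beta(\cdot,\eta)$ is transverse to $W_{df_k}$ wherever $df_k\ne0$. The preimages of the translates of $W_{df_k}$ foliate $K$ there. Choose finitely many vector fields $X_i$, smooth in $\eta$, that are tangent to these leaves, span them over $M_k$, and vanish near $\{df_k=0\}$.

Choose finitely many coefficient vectors $c^0=0,c^1,\dots$ such that a polynomial of degree at most $r_0$ is determined by its values on them. Choose a smooth loop $c(\theta_k)$ that rests on an interval at each of them. Let new parameters $\eta'$ vary the lengths of these intervals, keeping their sum fixed.

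For a small positive function $\tau$ on $K$, let $\gamma(\theta_k)$ be the image of $\sigma$ under the flow of $\sum c_i(\theta_k)X_i$ for time $\tau(\sigma)$. Replace $y$ by
$$y(\gamma(\theta_k),\eta;\theta_{k+1},\dots,\theta_N).$$
This is a laminate, because $\beta(\gamma(\theta_k),\eta)$ stays in one translate of $W_{df_k}$. Its mean lies in $Q$ by (1). If $\tau$ is strongly small, the earlier properties persist.

To check $(P_k)$, take a unit functional annihilating the $\eta'$-derivatives of the new mean. It has the same value at the images under $\beta$ of all the resting points. By Taylor's formula and the choice of the $c^i$, its derivatives of orders $1,\dots,r_0$ along the image of the leaf are $O(\tau)$, locally uniformly in $\sigma$.

That image is as $C^{r_0}$-close as we wish to $K\cap(\sigma+W_{df_k})$. Lemma 3(2) and compactness, applied on a locally finite cover of $K$ by compact sets, now give $(P_k)$ for small $\tau$.

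At the end, every unit functional annihilating the image of $d\beta$ has norm less than $\frac12$ on $T_\sigma Q$. So $d\beta$ has rank at least $\dim T_\sigma Q$, and $\beta$ is a submersion to $Q$ along $K\times0$. Since $j=\beta(\cdot,0)$ is an embedding, $\beta$ has a smooth right inverse on a neighbourhood $R$ of $j(K)$ that sends $j(\sigma)$ to $(\sigma,0)$. Shrinking $R$ completes the proof. ∎

### Proof of Proposition 6

**The linear problem.** For $\sigma\in K$, let $N_\sigma$ be the orthogonal complement of $T_\sigma K$ in $T_\sigma Q$. Near $\sigma$, the submanifold $K$ is the zero set of
$$F_\sigma(y)=\big(q(y)-B,\ \mathrm{pr}_{N_\sigma}(y-\pi y)\big)\in\mathfrak q\oplus N_\sigma.$$
The derivative $\Lambda=dF_\sigma(\sigma)$ is onto, with kernel $T_\sigma K$. Let $\Lambda^{-1}$ be its right inverse of least norm.

Along a smooth section $\sigma$ of $K$, put $Du=dd^*(\Lambda^*u)$. The operator $\Lambda D$ has symbol $|\xi|^2\Lambda\,\mathrm{pr}_{W_\xi}\Lambda^*$. This is positive definite by Lemma 3(1).

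Fix an exponent $r>n(N+1)$, and write $\|\cdot\|$ for the $L^r$ norm. There is a continuous function $A\ge1$ on $K$, *independent of the section*, with the following property. For every section $\sigma$ and all sufficiently large $\kappa$, the equation $(\Lambda D+\kappa)u=v$ is uniquely solvable, and
$$\big\|A^{-1}(|Du|+\kappa|u|)\big\|\le\|v\|,\qquad \|A^{-1}\nabla Du\|\le\|\nabla v\|+C\|v\|.\tag{6}$$
Here $C$ and the threshold for $\kappa$ may depend on the section.

This is the usual elliptic estimate with a parameter [Ag]. To see the independence of $A$, use a cover of bounded multiplicity by balls on which the leading coefficients and the weight are nearly constant. Mikhlin's theorem gives the frozen estimates, with constants locally bounded in terms of the value of $\sigma$. Cutoff and lower-order terms are absorbed for large $\kappa$. Differentiating the equation gives the second estimate.

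Choose $\varepsilon(\sigma)$ so small that the following hold on the $3\varepsilon$-ball about $\sigma$:

- the zero set of $F_\sigma$ is $K$;
- (G1) holds on all hyperplanes;
- replacing the left factor $\Lambda$ by $dF_\sigma$ keeps the above symbol invertible;
- $|dF_\sigma-\Lambda|\,(1+|\Lambda^{-1}|)\le(100A)^{-1}$.

Take $R$ from Lemma 8. Let $z$ be an admissible section of $R$, put $\sigma=\pi z$ and $F=F_\sigma$, and fix a large $\kappa$.

**Absorbing a smooth error.** Let $s=(s_1,s_2)$ be a $C^\infty$-small section of $\mathfrak q\oplus N_\sigma$ with $\int s_1\mu=0$. Write $s_1\mu=2d\Theta$, with $\Theta$ linear in $s_1$. Split $\Theta$ into finitely many terms, each supported in a chart and divisible by a coordinate differential. Successive applications of Lemma 7 give an admissible $z_s$ with
$$q(z_s)=B+s_1.$$
It depends continuously on $s$, and $z_0=z$.

By the inverse function theorem, we can solve pointwise
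$$\big(q(z_s)-q(z_s-\zeta),\ \mathrm{pr}_{N_\sigma}\zeta\big)=s,\qquad \zeta\perp\ker\Lambda.$$
The solution satisfies $|\zeta|\le2|\Lambda^{-1}||s|$ and $|\Lambda\zeta-s|\le|s|/(50A)$. Moreover $z_s-\zeta$ is a section of $R$.

Add to $z_s$ the exact form (5) for the laminates $y_{z_s-\zeta}$. The result $Z_s$ is admissible, and differs from a section of $K$ by $\zeta+O(\lambda^{-1})$. If $s$ and $\sup|Du|$ are small and $\lambda$ is large, we obtain
$$|F(Z_s+Du)-s-\Lambda Du|\le\frac{|s|+|Du|}{20A}+\frac C\lambda,\qquad |\nabla Z_s|\le C\lambda^N.\tag{7}$$

**The fixed point.** Given $v$, put $u=(\Lambda D+\kappa)^{-1}v$. This resolvent is compact on $L^r$. So we can fix a smoothing operator $J$ with $\kappa\|u-Ju\|\le\|v\|/100$. Define
$$c=\kappa\int(Ju)_{\mathfrak q}\,\mu,\qquad s=\kappa Ju-c,\qquad \mathcal Tv=v-c-F(Z_s+Du).$$

Since $z$ is closed and $Du$ is exact, $\int dq_z(Du)\mu=0$. Also $|dq_z-dq_\sigma|\le A^{-1}$. Integrating the $\mathfrak q$-component of $(\Lambda D+\kappa)u=v$ and using (6) gives $\kappa|\int u_{\mathfrak q}\mu|\le2\|v\|$. Hence $|c|\le3\|v\|$.

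Now
$$\mathcal Tv=\kappa(u-Ju)+\big(s+\Lambda Du-F(Z_s+Du)\big).$$
In its derivative, the only term involving third derivatives of $u$ is $(\Lambda-dF)\nabla Du$. Thus (6) and (7) give, with $C_1$ independent of $\lambda$,
$$\|\mathcal Tv\|\le\tfrac12\|v\|+C_1\lambda^{-1},\qquad \|\nabla\mathcal Tv\|\le\tfrac12\|\nabla v\|+C_1\lambda^N.$$

Consider the set
$$\mathcal C_\lambda=\{v:\|v\|\le2C_1\lambda^{-1},\ \|\nabla v\|\le2C_1\lambda^N\},$$
which is convex and compact in $L^r$. On this set, $s=O(\lambda^{-1})$ in every $C^k$ norm. The Gagliardo–Nirenberg inequality gives
$$\sup|Du|\le C\lambda^{-1+(N+1)n/r}\longrightarrow0.$$
So the smallness assumptions hold for large $\lambda$, and $\mathcal T$ maps $\mathcal C_\lambda$ to itself. The same inequality shows that $\mathcal T$ is continuous there. Schauder's theorem gives a fixed point.

At the fixed point, $F(Z_s+Du)=-c$. The closed forms $Z_s+Du$ represent the correct classes, so integrating the first component gives $c=0$.

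Finally, $u\in W^{3,r}\subset C^{2,\alpha}$ solves the nonlinear elliptic system $F(Z_s+Du)=0$, whose data are smooth. By elliptic regularity [Mo, §6.8], $u$ is smooth. Thus $Z_s+Du$ is an admissible section of $K$. ∎

## 6. The global construction

It remains to find an admissible section of $R$.

Choose a Morse function $t$ with one local minimum, one local maximum, and distinct critical values ordered by index. Let $M^\circ$ be the complement of the critical points. The nonempty levels of $t$ in $M^\circ$ are connected. From now on, $\xi=dt/|dt|$ and $a=z|_{\ker dt}$.

Call an admissible section $z$ *balanced* if
$$I_z(\tau):=\int_{t\le\tau}(q(z)-B)\mu$$
vanishes for all $\tau$. We use two elementary facts.

**(L1)** *An $n$-form compactly supported in $M^\circ$, with zero integral over every sublevel set, equals $d\Theta$ for some $\Theta$ compactly supported in $M^\circ$ with $dt\wedge\Theta=0$. For forms supported in a fixed compact set, the $C^1$ norms of $\Theta$ along the levels are bounded by a constant times those of the form.*

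Indeed, a partition of unity in $t$ reduces this to the product of an interval with a connected open part of a level. There we apply a fixed linear primitive operator for compactly supported top-degree forms of integral zero.

**(L2)** *Suppose $a$ is injective on an open subset of $M^\circ$ that meets every level in the support of $I_z$. Then $z$ can be balanced by adding an exact form compactly supported in that subset. The change in $a$ is $O(\|I_z\|_{C^0})$. The change in $z$, with its derivatives along the levels, is $O(\|I_z\|_{C^1})$.*

To see this, note that the covectors dividing some nonzero $a(u)$ form a set of dimension at most $p+b-1<n-1$. So locally there is a function $y$ for which $z$ remains injective on restriction to $\ker dt\cap\ker dy$. For $\psi=dy\wedge\psi'$, Stokes' theorem gives
$$I_{z+d\psi}(\tau)-I_z(\tau)=2\int_{t=\tau}(\psi\wedge z)_{\mathfrak q}.$$
Finitely many such $\psi$, supported in a thin tube around a short arc transverse to the levels, give a basis of $\mathfrak q$ on each of these levels. Cover the required levels by finitely many disjoint tubes, and multiply the $\psi$ by suitable functions of $t$. The constants remain uniform under $C^0$-small, $C^1$-bounded changes of $a$ in the tubes.

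### Step 1. A compact family of models

For a generic function $f$, the set $C=\{dt\wedge df=0\}$ is a disjoint union of embedded circles. It contains the critical points of $t$ and meets every level.

Since $M$ is oriented, $C$ has a closed neighbourhood $U$ that is a union of copies of $S^1\times D^{n-1}$. Choose the background metric to be a flat product there. Then $\sigma_*$ defines a constant, hence closed, section over $U$.

Choose $E\subset U_0$ of dimension $p+3$. Extend the inclusion of $L_3\oplus E$ in $T^*M|_U$ to a generic bundle map
$$\Xi:M\times(L_3\oplus E)\to T^*M.$$
Its kernels have dimension at most two. Indeed, kernel dimension three has codimension $3(p-\dim L)>n$.

Choose $\eta_\theta=\cos\theta\,\eta_1+\sin\theta\,\eta_2\in\Lambda^{p-3}E$ whose image in every quotient of $E$ by a four-dimensional subspace is nonzero, for every $\theta$. A generic choice works, because $\binom{p-1}2>4(p-1)+1$.

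For any orthonormal covectors $\xi,\zeta$ at any point, put
$$\tilde v=\zeta\wedge\Xi(\omega_3\wedge\eta_\theta).$$
We claim that its restriction to $T=\ker\xi$ is simple.

The space $\Xi^{-1}\langle\xi,\zeta\rangle$ has dimension at most four, so it is orthogonal to a block of $L_3$. Inner products with elements of this block are therefore induced by vectors in $\ker\xi\cap\ker\zeta$. Let $X(u)$ induce $\langle u\otimes\epsilon,\cdot\rangle$. Then the identities defining simplicity hold with
$$\gamma=-\zeta\wedge\Xi\big((w\otimes\epsilon)\wedge\eta_\theta\big)|_T.$$
Contracting with the vector inducing $\langle w\otimes\epsilon,\cdot\rangle$ shows that $\gamma\neq0$, by the choice of $\eta_\theta$. This proves the claim.

Let $\Gamma$ be the background Gram matrix of $\tilde v|_T$, and put $v=\tilde v\,\Gamma^{-1/2}$. Then $v|_T$ is simple and has Gram matrix $I$. Also $v(\theta+\pi)=-v(\theta)$, so $v$ has mean zero.

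Over $U$, the images of $v|_T$ and $\sigma_*|_T$ are orthogonal. Indeed, the components of $\xi\wedge v$ have degree $2$, $3$ or $4$ in $L_3$, while those of $\xi\wedge\sigma_*$ have degree $0$, $1$ or $\dim L$. By Lemmas 4 and 5, the *models*
$$(\cos\alpha\,\sigma_*+\sin\alpha\,v)|_T,\qquad 0\le\alpha\le\pi/2,$$
with $\alpha=\pi/2$ outside $U$, lie in $\mathcal A$ when paired with the background metric.

The models form a compact family. By the implicit function theorem, there is $\delta>0$ such that every $a$ within $\delta$ of a model has a nearby $G$ with $(a,G)\in\mathcal A$. We can take $G$ to depend smoothly on $a$ and on the parameters of the model.

### Step 2. A balanced section with ample restrictions

At each critical point $c$, choose $\sigma_c\in K$ very close to $\sigma_*$, with the background metric as its metric. Arrange that all its restrictions to hyperplanes lie outside $\mathcal B$, and that at least one is twisting. This is possible by the dimension counts of §3.

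Take $R$ and $j$ from Proposition 6, with $j(\sigma_c)$ so close to $\sigma_c$ that it retains these last two properties.

By transversality there is a smooth family of retractions $\pi_\xi$ onto $K$ along $W_\xi$, defined near $K$ for all unit $\xi$. If $j$ is close enough to the inclusion, then $j_\xi=j\circ(\pi_\xi j)^{-1}$ is defined and satisfies
$$j_\xi\sigma\in R\cap(\sigma+W_\xi),\qquad |j_\xi\sigma-\sigma|\le1.\tag{8}$$

Since $H^p(U)=0$, there is an admissible $z_0$ that is $\delta/2$-close to $\sigma_*$ on $U$ and equals the constant $j(\sigma_c)$ near each $c$. Its function $I_{z_0}$ vanishes near the extreme values of $t$. Balance $z_0$ by (L2), working in the interior of $U\setminus C$. It is unchanged on a smaller neighbourhood $U'$ of $C$.

Let $\chi:M\to[0,\chi_0]$ vanish near $C$ and equal a large constant $\chi_0$ outside $U'$. On $M\setminus C$, obtain $(\xi,\zeta)$ by orthonormalising $(dt,df)$. Then $v|_T=(df\wedge v'')|_T$ for some $v''$ of mean zero in $\theta$. With $\hat v''$ its primitive of mean zero, set
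$$z=z_0+d\big(\lambda^{-1}\chi\,\hat v''(x,\lambda f)\big).$$
Then $a=(z_0+\chi v)|_T+O(\lambda^{-1})$.

For $\chi_0$ large, and then $\lambda$ large, $a/\sqrt{1+\chi^2}$ is within $3\delta/4$ of the model with
$$\alpha=\frac\pi2\cdot\frac{\arctan\chi}{\arctan\chi_0}.$$
Stokes' theorem gives $I_z=O(\lambda^{-1})$. Balance $z$ by (L2), working near $C$ where $\chi=0$. This changes $a$ by $O(\lambda^{-1})$. Step 1 now provides a smooth $G$ over $M^\circ$ with $(a,G)\in\mathcal A$.

Next we put $a$ in general position. In a small ball in $M^\circ$ we can add an exact form equal to any small constant form on a smaller ball, and restore balance elsewhere by (L2). By Sard's theorem, finitely many such perturbations achieve the following open conditions:

- $a(x)\notin\mathcal B$ for every $x\in M^\circ$;
- the open set $O$ where $a$ is twisting meets every non-extreme level.

The first uses $\operatorname{codim}\mathcal B>n$. For the second, avoid the non-twisting set, which has codimension at least two, along finitely many arcs transverse to the levels.

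No perturbation is needed near the critical points, by the choice of $\sigma_c$. In particular, a small level sphere about an extremum has every normal direction, so it meets $O$. The section $G$ persists under these small perturbations.

### Step 3. Base points in $R$

The section $G$ and the background normal give a section $\sigma(x)$ of $\widetilde K$ with restriction $a(x)$. Near a critical point, both it and $\pi_\xi z(x)$ are close to $\sigma_*$, and their metrics are close to the background metric. Since $\widetilde K\to\mathsf A$ is a submersion there, we can interpolate within its fibres. So we may assume $\sigma(x)=\pi_\xi z(x)$ near the critical points.

Because $a(x)\notin\mathcal B$, the complement of $K$ has codimension greater than $n$ in each regular fibre. Stratify this semialgebraic complement compatibly with its projection to $\mathsf A$. Transversality lets us perturb $\sigma$ into $K$, keeping $a$ fixed and making no change near the critical points. We still have $(a,G)\in\mathcal A$.

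Put $\hat\sigma=j_\xi\sigma$. This is a section of $R\cap V_a$ over $M^\circ$. As $x$ tends to a critical point $c$, it tends to $z(c)$. Since $R$ is open in $Q$ and $Q\cap V_a$ is affine, linear interpolation lets us arrange $\hat\sigma=z$ near the critical points.

Let $\Omega_x$ be the component of $\hat\sigma(x)$ in $R\cap V_{a(x)}$. We claim that
$$\hat\sigma(x)+D_{a(x)}+\{\text{shifts}\}\ \subset\ \operatorname{conv}\Omega_x.\tag{9}$$

Let $Y$ be the component of $G$ in $Y_a$. The pairs $(G',\nu)$ with $G'\in Y$ that belong to $K$ form a connected dense subset of all such pairs. The map $j_\xi$ sends this subset into $\Omega_x$.

By (8), an affine function bounded above on $\Omega_x$ is therefore bounded above on all $z(G',\nu)$ with $G'\in Y$. By (3), it is constant along shifts. By (2), wideness and (G2), it is constant along $D_a$.

The set $\operatorname{conv}\Omega_x$ is open and convex in $Q\cap V_a$, and contains $\hat\sigma(x)$. The separation theorem now gives (9).

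### Step 4. Moving $z$ into the convex hull

The form $m_a(\hat\sigma-z)\mu$ has compact support in $M^\circ$. By (1), its $\mathfrak q$-part is $\frac12(B-q(z))\mu$. This has zero sublevel integrals, because $z$ is balanced.

Since $O$ meets every non-extreme level, we can choose a $\mathfrak k$-valued $n$-form $\omega$, compactly supported in $O$, that cancels the sublevel integrals of the $\mathfrak k$-part.

Apply (L1) and Lemma 7 to $m_a(\hat\sigma-z)\mu+\omega$. We obtain an admissible $z'$ with the same restriction $a$, equal to $\hat\sigma$ near the critical points, and satisfying
$$m_a(z'-\hat\sigma)\mu=\omega.$$
Outside $O$, the difference $z'-\hat\sigma$ lies in $D_a$. On $O$, it lies in $D_a+\{\text{shifts}\}$, by the definition of twisting. Hence $z'$ is a section of $Q$, and $z'(x)\in\operatorname{conv}\Omega_x$ by (9).

### Step 5. The last oscillation

We use Gromov's loop lemma ([G, §2.4]; see also [MDN, §3]):

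> Let an open subset of an affine bundle have a smooth section $\hat\sigma$. Let $z'$ be a smooth section of the bundle lying, in each fibre, in the convex hull of the component containing $\hat\sigma$. Then there is a smooth family of loops in the open subset with means $z'$. If $z'=\hat\sigma$ near a closed set, the loops can be taken constant near that set.

Apply it to $R\cap V_a\subset Q\cap V_a$ over $M^\circ$. We get loops
$$\gamma(x,\theta)=z'(x)+dt\wedge w(x,\theta)\in R,$$
where $w$ has mean zero and vanishes near the critical points. The loops extend over $M$, so their image is compact in $R$.

Let $\hat w$ be the primitive of $w$ with mean zero. Put
$$\psi=\lambda^{-1}\hat w(x,\lambda t),\qquad z_\lambda=z'+d\psi=\gamma(x,\lambda t)+\lambda^{-1}(d_x\hat w)(x,\lambda t).$$
Since $z'$ and $\gamma$ lie in $Q$, formula (1) shows that $(\psi\wedge z')_{\mathfrak q}$ vanishes on the levels. By Stokes' theorem,
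$$I_{z_\lambda}(\tau)=\lambda^{-2}\int_{t=\tau}(\hat w\wedge d_x\hat w)_{\mathfrak q}.$$
This is $O(\lambda^{-1})$ in $C^1$.

Balance $z_\lambda$ by (L2). It still differs from $\gamma(x,\lambda t)$ by $O(\lambda^{-1})$, together with its derivatives along the levels. The same bound therefore holds for $q(z_\lambda)-B$, which is supported in a fixed compact subset of $M^\circ$.

Now (L1) and Lemma 7 make $q=B$ exactly, by adding an exact form of size $O(\lambda^{-1})$. The resulting admissible section of $Q$ is within $O(\lambda^{-1})$ of a compact subset of the open set $R$. For large $\lambda$ it lies in $R$.

Proposition 6 gives an admissible section $z$ of $K$, and Lemma 3(1) gives its smooth metric $g$. Both $z(u)$ and $*_gz(u)=z(Su)$ are closed, so $z(u)$ is the harmonic representative of $u$. Since $z$ is pointwise isometric, Theorem A follows. ∎

## References

[Ag] S. Agmon, On the eigenfunctions and on the eigenvalues of general elliptic boundary value problems, *Comm. Pure Appl. Math.* 15 (1962).

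[AZ] M. Amann and W. Ziller, Geometrically formal homogeneous metrics of positive curvature, arXiv:1407.6201.

[Bä] C. Bär, Geometrically formal 4-manifolds with nonnegative sectional curvature, *Comm. Anal. Geom.* 23 (2015).

[BM] A. Berdnikov and F. Manin, Scalable spaces, *Invent. Math.* 229 (2022); arXiv:1912.00590.

[FHT] Y. Félix, S. Halperin and J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.

[G] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[GN] J.-F. Grosjean and P.-A. Nagy, On the cohomology algebra of some classes of geometrically formal manifolds, arXiv:math/0606095.

[H] M. Hochster, Grassmannians and their Schubert subvarieties are arithmetically Cohen–Macaulay, *J. Algebra* 25 (1973).

[K1] D. Kotschick, On products of harmonic forms, *Duke Math. J.* 107 (2001), 521–531.

[K2] D. Kotschick, Geometric formality and non-negative scalar curvature, arXiv:1212.3317.

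[KT] D. Kotschick and S. Terzić, Geometric formality of homogeneous spaces and of biquotients, *Pacific J. Math.* 249 (2011).

[MDN] P. Massot, F. van Doorn and O. Nash, Formalising the $h$-principle and sphere eversion, arXiv:2210.07746.

[Mo] C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.

[MŠ] S. Müller and V. Šverák, Convex integration with constraints and applications to phase transitions and partial differential equations, *J. Eur. Math. Soc.* 1 (1999).

[T] S. Terzić, On geometric formality of rationally elliptic manifolds in dimensions 6 and 7, *Publ. Inst. Math. (Beograd)* 103(117) (2018), 211–222.
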